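\documentclass{amsart}
\usepackage{geometry}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\dist}{dist}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\eps}{\epsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\mass}{\mathfrak{m}}

\title{A Mizohata--Takeuchi inequality with algebraic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $E$ be the extension operator of a compact $C^2$ hypersurface in $\RR^n$ with definite second fundamental form. For every weight $w$, we bound $\int_{B_R}|Ef|^2w$ by $R^\eps\|f\|_2^2$ times the supremum of $(\deg\gamma)^{-1}\int_\gamma w$ over real algebraic curves $\gamma$. With lines alone, this is the local Mizohata--Takeuchi conjecture, which is false. As a consequence we get a trace inequality on algebraic hypersurfaces with the sharp dependence on the degree.
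\end{abstract}

\maketitle

The Mizohata--Takeuchi conjecture predicted that weighted $L^2$ norms of a Fourier extension are controlled by the integrals of the weight along lines. It has recently been disproved, even for the sphere and even with an $R^\eps$ loss. In this paper we show that the prediction becomes correct, for all weights and in all dimensions, when lines are replaced by algebraic curves and each curve is charged its degree.

Let $n\ge2$, and let $S$ be a compact subset of a $C^2$ hypersurface in $\RR^n$ whose second fundamental form is definite. Write
$$Ef(x)=\int_S e^{ix\cdot\omega}f(\omega)\,d\sigma(\omega).$$
Fix an open symmetric set $\Omega$ of unit vectors that contains all the unit normals of $S$. If $P=(P_1,\dots,P_{n-1})$ is a tuple of non-constant real polynomials on $\RR^n$, we put $\deg P=\prod_j\deg P_j$. We let $\Gamma(P)$ be the set of $x\in\RR^n$ such that $P(x)=0$ and the kernel of $DP(x)$ is a line spanned by a vector of $\Omega$. For a Borel function $w\ge0$, define
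$$\cA(w)=\sup_P\frac1{\deg P}\int_{\Gamma(P)}w\,d\cH^1 .$$

\begin{theorem}\label{main}
For every $\eps>0$ there is a constant $C=C(\eps,S,\Omega)$ so that for all $R\ge1$, all $w\ge0$ and all $f\in L^2(S)$,
\begin{equation}\label{maineq}
\int_{B_R}|Ef|^2w\le CR^\eps\cA(w)\|f\|_{L^2(S)}^2 .
\end{equation}
\end{theorem}

The constant does not depend on any measure of the complexity of $w$. The theorem is useful because $\cA(w)$ can be estimated by B\'ezout's theorem. Here are two consequences.

\begin{cor}\label{flux}
Let $a>0$, and let $Q$ be a real polynomial of degree $D\ge1$. Let $Z$ be the set of $x$ such that $Q(x)=0$, $\nabla Q(x)\ne0$, and $|u\cdot\nabla Q(x)|\ge a|\nabla Q(x)|$ for every unit normal $u$ of $S$. Then
$$\int_{Z\cap B_R}|Ef|^2\,d\cH^{n-1}\le C(\eps,S,a)R^\eps D\|f\|_{L^2(S)}^2 .$$
\end{cor}

\begin{cor}\label{generic}
Let $X\subset B_R$ be a union of $J$ unit balls. Suppose that, for each $D\ge 1$, the $1$-neighborhood of the zero set of any polynomial of degree $D$ meets at most $AD^n$ of these balls. Then
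$$\int_X|Ef|^2\le C(\eps,S)R^\eps A^{1-\frac1n}J^{\frac1n}\|f\|_{L^2(S)}^2 .$$
\end{cor}

For an arbitrary union of $J$ unit balls, the Stein--Tomas theorem gives $J^{2/(n+1)}$, and the Knapp example shows that this is sharp. Corollary \ref{generic} lowers the exponent to $1/n$ for sets in general position, with no assumption on how the balls are spaced.

\subsection{Background on weighted estimates}

The local Mizohata--Takeuchi conjecture is \eqref{maineq} with the supremum in $\cA(w)$ taken only over lines. For the sphere and radial weights, using lines in all directions, it was proved by Barcel\'o, Ruiz and Vega \cite{BRV} and by Carbery and Soria \cite{CS}. More recently, Mulherkar \cite{Mu} treated a class of random weights, and Hao, Wang and Zhang \cite{HWZ} treated indicator weights of bounded complexity in the plane. For general weights, the best known result is due to Carbery, Iliopoulou and Wang \cite{CIW}, and it loses a factor $R^{\frac{n-1}{n+1}+\eps}$. See \cite{Sh} for a recent account.

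Cairo \cite{Ca} showed that a loss of $\log R$ cannot be avoided. Cairo and Zhang \cite{CZ} then showed that the exponent $\frac{n-1}{n+1}$ is sharp for some strictly convex $C^2$ hypersurfaces. Finally, Cairo, Gottlieb Fenves, Kova\v{c}, Oliveira, Zakharov and Zhang \cite{CGKOZZ} proved that a power of $R$ must be lost for the sphere and the paraboloid.

These counterexamples leave the problem of finding a geometric quantity that can take the place of the line integrals. Theorem \ref{main} gives a solution. It applies to the sphere, the paraboloid and the strictly convex hypersurfaces of \cite{CZ}. It also describes all counterexamples for these surfaces: the weight must concentrate on a curve of higher degree (see Theorem \ref{sets}).

One reason for the interest in the conjecture was its link with the multilinear restriction problem of Bennett, Carbery and Tao \cite{BCT}. Carbery, H\"anninen and Valdimarsson \cite{CHV} observed that it would imply the endpoint multilinear estimate, by way of the weights in Guth's proof of the endpoint multilinear Kakeya inequality \cite{G1}. Those weights are built from surface measures of algebraic hypersurfaces of arbitrarily high degree. Corollary \ref{flux} says that, up to $R^\eps$, the transversal part of such a hypersurface obeys the bound that one would guess by counting its intersections with a line.

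We do not remove the factor $R^\eps$, and we do not treat surfaces with indefinite or degenerate curvature. We also do not improve the exponent of \cite{CIW} for lines, which is impossible in the $C^2$ class by \cite{CZ}.

\subsection{Examples}

Suppose that $S$ is a small cap around a point with normal $e_n$, and let $Z$ consist of $D$ horizontal hyperplanes near the origin. By Plancherel's theorem, each hyperplane carries $\sim\|f\|_2^2$ of the $L^2$ mass of $Ef$. So the power of $D$ in Corollary \ref{flux} is sharp.

Next, let $w$ be the indicator function of $J$ unit balls satisfying the hypothesis of Corollary \ref{generic} with $A\sim1$. The proof of that corollary shows that $\cA(w)\lesssim J^{1/n}$. This remains true if all the balls lie along one Lipschitz curve with tangents in $\Omega$. So $\cA(w)$ can be much smaller than the supremum of the integrals of $w$ over such Lipschitz curves.

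On the other hand, \eqref{maineq} is only a sufficient condition. If $S$ is the unit circle and $w$ is the indicator function of an annulus of radius $R$ and width $1$, then $\cA(w)\gtrsim R$. The best constant for this weight is $\sim R^{1/2}$, by \cite{BRV,CS}.

\subsection{Polynomial partitioning and weighted estimates}

We sketch the proof for $w=1_X$. Polynomial partitioning was introduced by Guth and Katz \cite{GK}. We use the division into cellular, transverse and tangential contributions from \cite{G2}, and the descent through lower-dimensional varieties from \cite{G3}.

Suppose that we cut $X$ into about $d^n$ cells $X_i$, which share $\int_X|Ef|^2$ equally and are such that each line meets about $d$ of them. A typical cell then carries a fraction $d^{-n}$ of the integral and sees a fraction $d^{1-n}$ of the wave packets. So passing to one cell costs a factor $d$. To recover it, we need to know that, up to logarithms,
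\begin{equation}\label{heur}
\sum_i\cA(1_{X_i})\lesssim d^{n-1}\cA(1_X).
\end{equation}
For lines alone there is no such inequality. For curves of all degrees, taking the union of the best curves in the cells gives \eqref{heur} with $d^n$ in place of $d^{n-1}$, which gains nothing.

The main new idea is to glue these curves more efficiently. We construct the partition together with polynomials $q_i$ of degree $d$, so that $q_i$ dominates all the others on the $i$-th cell. Suppose that the best curve for $X_i$ is cut out by polynomials $P_{i,j}$ of degree $\Delta_j$. If $k_j\sim\Delta_j\log R$, then the polynomials $\sum_iq_i^{k_j}P_{i,j}$ cut out a single curve which follows each of the given curves in its own cell. Each of the $n-1$ degrees has been multiplied by about $d$, and this gives \eqref{heur}.

If the partition fails, then $X$ concentrates near a hypersurface of degree at most $d$. For wave packets that cross the hypersurface, we pass to a smaller scale. For wave packets tangent to it, we slice $X$ by nearby level sets and continue in one slice. A curve in a slice is also a curve in $\RR^n$, so slicing is compatible with $\cA$. The curvature of $S$ ensures that tangent wave packets cannot concentrate on one slice.

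Normalizing the amount of mass near a variety by its degree is familiar in incidence geometry, for instance from the work of Walsh \cite{W}.

\subsection{Outline of the paper}

Section \ref{secpart} proves the partitioning theorem. Section \ref{secprelim} reduces the results above to a statement about sets and sets up wave packets. Section \ref{secind} contains the gluing argument and the induction. The induction relies on two lemmas about tubes near a variety, which are proved in Section \ref{secgeom}.

\section{Polynomial partitioning with separating polynomials}\label{secpart}

In this section, constants depend only on the dimension $m$. We will often use the following fact, which follows from the maximum principle on complex lines. If $p$ is a polynomial map of degree at most $d$ and $|x|\le R$, with $R\ge1$, then
\begin{equation}\label{growth}
\sup_{|z|\le2R}|p(z)|\le(3R)^d\sup_{|z-x|\le1}|p(z)|,
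\end{equation}
where $z$ is complex on both sides.

\begin{theorem}\label{part}
Let $d\ge2$, $s\ge2$ and $R\ge10$. Let $\mu\ne0$ be a measure on $B_R\subset\RR^m$ with bounded density and total mass $\|\mu\|$. Then at least one of the following holds.

\emph{Cellular case.} There are $\gtrsim d^m$ Borel sets $O_i\subset B_R$ with $\mu(O_i)\gtrsim(d\log d)^{-m}\|\mu\|$. Their $s$-neighborhoods are disjoint, and each line meets $\lesssim d\log d$ of these neighborhoods. There are real polynomials $q_i$ of degree at most $d$, bounded by $1$ on $\{z\in\CC^m:|z|\le2R\}$, so that if $z\in\CC^m$ is within distance $s$ of $O_i$, then
\begin{equation}\label{dominate}
|q_i(z)|\ge R^{-2d},\qquad |q_{i'}(z)|\le\tfrac23|q_i(z)|\quad\text{for } i'\ne i.
\end{equation}

\emph{Algebraic case.} There are a real polynomial $Q$ of degree at most $d$ and a Borel set $W\subset B_R$ with $\mu(W)\gtrsim(d^{2m+1}\log R)^{-1}\|\mu\|$, so that for $x\in W$ and $z\in\CC^m$ with $|z-x|\le s$,
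\begin{equation}\label{wall}
|Q(x)|\lesssim s,\qquad 1\le|\nabla Q(x)|\le2,\qquad|\nabla Q(z)-\nabla Q(x)|\le|z-x|/s .
\end{equation}
\end{theorem}

The proof uses no topology. Let $M=\binom{d+m}{m}$, and let $\Phi:\RR^m\to\RR^M$ be a map whose coordinates form a basis of the real polynomials of degree at most $d$. It never vanishes, so we can put $u=\Phi/|\Phi|$. We measure the distance between non-zero vectors of $\RR^M$ by the angle between the lines that they span. The first lemma is a version of radial isotropic position \cite{Ba,F}.

\begin{lemma}\label{isotropic}
We can choose $\Phi$ so that $\int(u\cdot e)^2d\mu=\|\mu\|/M$ for every unit vector $e$.
\end{lemma}

\begin{proof}
Start with any basis $\Phi_0$, and consider $\int\log|A\Phi_0|\,d\mu$ as a function of $A\in SL_M(\RR)$. Since $\mu$ has bounded density and bounded support, $\int\log|p|\,d\mu$ is bounded below on the unit sphere of the space of polynomials of degree at most $d$. So our function is at least $\|\mu\|\log\|A\|$ minus a constant. It is also continuous, and hence attains a minimum. Put $\Phi=A\Phi_0$ for a minimizer $A$. The first variation gives $\int u\cdot Hu\,d\mu=0$ for every matrix $H$ of trace zero. Thus $\int uu^Td\mu$ is a multiple of the identity, and its trace is $\|\mu\|$.
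\end{proof}

The second lemma uses the standard device of taking powers of a Gram matrix, as in \cite{Al}.

\begin{lemma}\label{packing}
Suppose that $x_1,\dots,x_k$ lie in an affine subspace of dimension $l$, and that the vectors $u(x_i)$ make pairwise angles at least $1/100$. Then $k\lesssim(d\log d)^l$.
\end{lemma}

\begin{proof}
For some integer $p\lesssim\log(2k)$, the matrix $((u(x_i)\cdot u(x_{i'}))^p)$ has off-diagonal entries of size at most $1/(2k)$. Its diagonal entries are $1$, so it is invertible. Hence the polynomials $(\Phi(x)\cdot u(x_i))^p$ are linearly independent on the subspace. This gives $k\le(pd+1)^l$, and the bound follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{part}]
Choose $\Phi$ by Lemma \ref{isotropic}, and put $L=10^4ms$. For a coordinate $p$ of $\Phi$, let $b_k(x)=\max_{|\beta|=k}|\partial^\beta p(x)|$. Call $x\in B_R$ \emph{quiet} if $b_{k+1}(x)\le b_k(x)/L$ for every $k\ge0$ and every coordinate $p$.

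Suppose that $x$ is not quiet. Choose a coordinate $p$ for which the condition fails, and take the largest $k$ with $b_{k+1}(x)>b_k(x)/L$. There is a derivative $Q=\partial^\beta p$ with $|\beta|=k$ and $|\nabla Q(x)|\ge b_{k+1}(x)$. Then $|Q(x)|<L|\nabla Q(x)|$. Also $b_{k+1+l}(x)\le L^{-l}b_{k+1}(x)$ for all $l\ge1$, so Taylor's formula gives
$$|\nabla Q(z)-\nabla Q(x)|\le|\nabla Q(x)|\,\frac{|z-x|}{2s}\qquad\text{for }|z-x|\le s.$$
There are $\lesssim d^{2m}$ choices of $Q$. For each of them, this inequality and \eqref{growth} show that $|\nabla Q(x)|$ lies in one of $\lesssim d\log R$ dyadic ranges. If the points that are not quiet carry at least half of $\mu$, we pigeonhole and rescale $Q$, and we are in the algebraic case.

So suppose that the quiet points carry at least half of $\mu$. At a quiet point $x$, Taylor's formula gives
\begin{equation}\label{quiet}
|\Phi(z)-\Phi(x)|\le10^{-3}|\Phi(x)|\qquad\text{for } z\in\CC^m,\ |z-x|\le s.
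\end{equation}
Among the values of $u$ at quiet points, choose a maximal set $e_1,\dots,e_{k_0}$ with pairwise angles at least $1/100$. By Lemma \ref{packing}, $k_0\lesssim(d\log d)^m$. Partition the quiet points into Borel sets $O_i$ so that $u$ is within angle $1/100$ of $e_i$ on $O_i$.

Call $i$ heavy if $\mu(O_i)\ge\|\mu\|/(4k_0)$. The heavy sets have total mass at least $\|\mu\|/4$. Keep a maximal family of heavy indices whose vectors $e_i$ make pairwise angles at least $1$. On every heavy set, $u$ is within angle $1.01<\pi/3$ of one of the kept vectors. By Lemma \ref{isotropic}, the set where $u$ is within angle $\pi/3$ of a given vector has mass at most $4\|\mu\|/M$. So we have kept at least $M/16\gtrsim d^m$ indices.

By \eqref{quiet}, $u$ is within angle $0.012$ of $e_i$ on the real $s$-neighborhood of $O_i$. So the kept neighborhoods are disjoint, and Lemma \ref{packing} with $l=1$ bounds the number of them that meet a line. Finally, put
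$$q_i(z)=\frac{\Phi(z)\cdot e_i}{\sup_{|z'|\le2R}|\Phi(z')|}.$$
If $x\in O_i$ and $|z-x|\le s$, then \eqref{quiet} gives $|\Phi(z)\cdot e_i|\ge0.99|\Phi(x)|$, and $|\Phi(z)\cdot e_{i'}|\le0.56|\Phi(x)|$ for the other kept indices $i'$. Together with \eqref{growth} and \eqref{quiet}, this proves \eqref{dominate}.
\end{proof}

\section{Preliminaries}\label{secprelim}

\subsection{Reduction to sets}

We will prove the following form of Theorem \ref{main}. A set is $2$-separated if its points are at distance at least $2$ from each other.

\begin{theorem}\label{sets}
Let $R\ge1$, and let $X\subset B_R$ be a non-empty Borel set. There are a $2$-separated set $\Lambda\subset X$ and a tuple $P$ so that $\cH^1(\Gamma(P)\cap B(\lambda,1))\ge1$ for each $\lambda\in\Lambda$, and so that for all $f$,
$$\int_X|Ef|^2\le C(\eps,S,\Omega)R^\eps\,\frac{|\Lambda|}{\deg P}\,\|f\|_2^2 .$$
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}]
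We may assume that $w$ is supported in $B_R$ and that $0<\cA(w)<\infty$. Let $h$ be the indicator function of $B(0,\sqrt n)$. Since $Ef$ has bounded Fourier support, $|Ef|^2\lesssim|Ef|^2*(1+|\cdot|)^{-n-1}$. A translate of $Ef$ is the extension of a function with the same $L^2$ norm. So for every finite measure $\varpi$,
\begin{equation}\label{smooth}
\sup_{\|f\|_2=1}\int|Ef|^2d\varpi\lesssim\sup_{\|f\|_2=1}\int|Ef|^2(\varpi*h).
\end{equation}
Let $w^*=w*1_{B(0,\sqrt n+1)}$. By translation invariance, $\cA(w^*)\lesssim\cA(w)$.

Put $X_t=\{w*h>t\}$. If $\lambda\in X_t$, then $w^*>t$ on $B(\lambda,1)$. Using a line through $\lambda$, we see that $X_t$ is empty unless $t\lesssim\cA(w)$. If $\Lambda$ and $P$ are given by Theorem \ref{sets} for $X_t$, then $t|\Lambda|/\deg P\le\cA(w^*)$. Therefore
$$\int_{X_t}|Ef|^2\lesssim\min\big(R^n,\ R^{\eps/2}\cA(w)/t\big)\|f\|_2^2 .$$
We integrate over $0<t\lesssim\cA(w)$ and apply \eqref{smooth}.
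\end{proof}

\begin{proof}[Proof of Corollary \ref{flux}]
Let $\Omega$ be the open $a/2$-neighborhood of the set of unit normals. Let $\varpi$ be surface measure on $Z\cap B_R$, and put $w=\varpi*h$. The map $(x,z)\mapsto x-z$ from $\Gamma(P)\times Z$ to $\RR^n$ has Jacobian at least $a/2$. Each preimage of a point $y$ gives a non-degenerate solution of the system $P(x)=0$, $Q(x-y)=0$. By B\'ezout's theorem, there are at most $D\deg P$ of these. The area formula now gives $\cA(w)\lesssim D/a$. We apply Theorem \ref{main} and \eqref{smooth}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{generic}]
Let $\Omega$ be the whole sphere, and take $\Lambda$ and $P$ from Theorem \ref{sets}. One of the $P_j$ has degree at most $(\deg P)^{1/(n-1)}$, and $\Lambda$ lies in the $1$-neighborhood of its zero set. So $|\Lambda|\lesssim A(\deg P)^{n/(n-1)}$. Also $|\Lambda|\lesssim J$. Taking a geometric mean gives $|\Lambda|\lesssim A^{1-1/n}J^{1/n}\deg P$.
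\end{proof}

\subsection{Normalizations and parameters}

Write $x=(x',x_n)$. Let $\kappa>0$ be small, depending on $n$, $S$ and $\Omega$. We cut $S$ into finitely many pieces and apply an orthogonal map to each. It suffices to prove Theorem \ref{sets} for each piece, because we can then keep the pair $(\Lambda,P)$ with the largest ratio.

So we may assume that $S$ is the graph over a compact set $V_0\subset\RR^{n-1}$ of a function $\varphi$. This function is defined on a convex open set containing $V_0$, and it satisfies
\begin{equation}\label{convex}
|\nabla\varphi|\le\kappa,\qquad C^{-1}I\le\nabla^2\varphi\le CI .
\end{equation}
We may also assume that $\Omega$ contains every unit vector within angle $C_n\kappa$ of $e_n$, where $C_n$ is a large dimensional constant. These assumptions are not affected by permuting $x_1,\dots,x_{n-1}$.

Let $\delta>0$ be small in terms of $\eps$ and $n$, and put
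$$K=\lceil R^\delta\rceil,\qquad d=\lceil R^{\delta^2}\rceil .$$
From now on, implicit constants may depend on $S$, $\Omega$ and $\delta$. Exponents written as $O(1)$ depend only on $n$. Theorem \ref{sets} is trivial for bounded $R$, so we take $R$ as large as we like. In particular, $d^{O(1)}\le K$.

\subsection{Wave packet decomposition}

We work at scales $K^6\le r\le2R$, and we always write $\rho=dr^{1/2}$. Let
$$\Sigma_r=\{(\xi,\tau):\dist(\xi,V_0)\le r^{-1/4},\ |\tau-\varphi(\xi)|\le1/r\},$$
and suppose that $F\in L^2(\RR^n)$ has Fourier support in $\Sigma_r$.

Take a smooth partition of unity $\chi_\theta(\xi)=\chi(r^{1/2}(\xi-\theta))$, where $\theta\in r^{-1/2}\ZZ^{n-1}$ and $\chi\ge0$ has compact support. Put $F_\theta=\chi_\theta(D')F$, where the multiplier acts in $x'$. We only keep the $O(r^{(n-1)/2})$ values of $\theta$ for which this can be non-zero. Put $v(\xi)=(-\nabla\varphi(\xi),1)$.

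Fix $N$ large in terms of $\delta$. Choose $\psi$ on $\RR^{n-1}$ with $\psi(y)\sim(1+|y|)^{-N}$, with $\int\psi=1$, and with Fourier support in the unit ball. Such a function is obtained by convolving $(1+|y|)^{-N}$ with a non-negative Schwartz function that has small Fourier support. By Poisson summation, the integer translates of $\psi$ sum to $1$. We take $\chi$ and $\psi$ invariant under permutations of the coordinates.

A wave packet is indexed by a pair $T=(\theta,y)$ with $y\in r^{1/2}\ZZ^{n-1}$. It has direction $v_T=v(\theta)$ and axis $\ell_T(t)=(y,0)+tv_T$. Define
$$\psi_T(x)=\psi\big(r^{-1/2}(x'+x_n\nabla\varphi(\theta)-y)\big),\qquad F_T=\psi_TF_\theta,\qquad\mass(T)=\frac1r\int\psi_T|F_\theta|^2 .$$
For a set $\TT$ of wave packets, let $F_\TT=\sum_{T\in\TT}F_T$ and $\mass(\TT)=\sum_{T\in\TT}\mass(T)$.

\begin{lemma}\label{packets}
The wave packets have the following properties.
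\begin{enumerate}
\item $F=\sum_TF_T$ and $\sum_T\mass(T)\le r^{-1}\|F\|_2^2$.
\item The Fourier support of $F_T$ lies in $\{|\xi-\theta|\lesssim r^{-1/2},\ |\tau-\varphi(\xi)|\lesssim1/r\}$.
\item For every $t$, $\|F_\TT(\cdot,t)\|_{L^2(\RR^{n-1})}^2\lesssim\mass(\TT)$.
\item If $k$ values of $\theta$ occur in $\TT$, then $|F_\TT|^2\lesssim kr^{-(n-1)/2}\mass(\TT)\lesssim\mass(\TT)$.
\item If $\dist(x,\ell_T)>\rho$ for all $T\in\TT$, then $|F_\TT(x)|^2\lesssim R^{-100n}\mass(\TT)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Property 1 follows from the two partitions of unity and Plancherel's theorem. The Fourier support of $\psi_T$ lies in $\{(\zeta,\zeta\cdot\nabla\varphi(\theta)):|\zeta|\le r^{-1/2}\}$, which gives Property 2.

These supports have bounded overlap as $\theta$ varies. For fixed $\theta$, any partial sum of the $\psi_T$ is at most $1$. Hence $\|F_\TT\|_2^2\lesssim r\,\mass(\TT)$. Property 3 follows by Cauchy--Schwarz in $\tau$.

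The Fourier support of $F_\theta$ lies in a box dual to a tube of radius $r^{1/2}$ and length $r$ in the direction $v(\theta)$. So $|F_\theta(x)|^2$ is bounded by a rapidly decaying average of $|F_\theta|^2$ over translates of that tube near $x$. On the scale of the tube, $\psi_T$ varies at most polynomially. Therefore
$$|F_T(x)|^2\lesssim r^{-(n-1)/2}\psi_T(x)\,\mass(T).$$
By Cauchy--Schwarz, $|F_\TT(x)|^2\lesssim r^{-(n-1)/2}\mass(\TT)\sum_{T\in\TT}\psi_T(x)$. This gives Property 4, and also Property 5 if $N$ is large enough.
\end{proof}

We also fix a Schwartz function $\psi_0$ on $\RR^n$ with $|\psi_0|\ge1$ on $[-1,1]^n$ and with Fourier support in $B(0,1/10)$.

\section{The inductive argument}\label{secind}

\subsection{The inductive setup}

Let $0\le c\le n-1$ and $m=n-c$. Write $\pi(x)=(x_{c+1},\dots,x_n)\in\RR^m$.

\begin{definition}\label{config}
A \emph{configuration} of codimension $c$ at scale $r$ consists of the following data:
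\begin{itemize}
\item real polynomials $Q_1,\dots,Q_c$ of degree at most $d$, where $Q_j$ depends only on $x_j,\dots,x_n$;
\item a non-empty Borel set $X\subset B_R$, contained in a cube of side $r$, on which all the $Q_j$ vanish;
\item a function $F\in L^2$ with Fourier support in $\Sigma_r$, and a set $\TT$ of its wave packets.
\end{itemize}
For all $x\in X$, all $j\le c$, and all $z\in\CC^n$ with $|z-x|\le Kr^{1/2}$, we require that
\begin{equation}\label{C1}
|\nabla Q_j(x)|\le2,\quad|\partial_jQ_j(x)|\ge\frac1n,\quad|\partial_nQ_j(x)|\le3\kappa,\quad|\nabla Q_j(z)-\nabla Q_j(x)|\le\frac{|z-x|}{Kr^{1/2}},
\end{equation}
and that
\begin{equation}\label{C2}
|v_T\cdot\nabla Q_j(z)|\le dr^{-1/2}\qquad\text{whenever }T\in\TT\text{ and }\dist(x,\ell_T)\le10\rho .
\end{equation}
\end{definition}

Let $\nabla'$ be the gradient in $x'$. The vectors $\nabla'Q_j(x)$ form a triangular system, so by \eqref{C1} they are linearly independent with uniform bounds. Each fiber of $\pi$ contains at most $d^c$ points of $X$. We give $X$ the measure $\nu_c$ defined by
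$$\int_Xg\,d\nu_c=\int_{\RR^m}\ \sum_{x\in X,\ \pi(x)=y}g(x)\,dy .$$
Thus $\nu_c(X)\le d^cr^m$.

Next we define a version of the ratio $|\Lambda|/\deg P$ that is stable under gluing.

\begin{definition}\label{witness}
A \emph{$c$-witness} for a set $X\subset B_R$ consists of a non-empty $2$-separated set $\Lambda\subset X$ and, for each $c<j<n$, a power of two $\Delta_j\ge1$ and a real polynomial $P_j$ on $\RR^n$. The polynomial $P_j$ must have degree at most $\Delta_j$ and be bounded by $1$ on $\{z\in\CC^n:|z|\le2R\}$. For each $\lambda\in\Lambda$, there must be real polynomials $U_j$ and vectors $a_j\in\RR^n$ so that on the complex ball $|z-\lambda|<2$,
\begin{equation}\label{W1}
|U_j(z)|\ge R^{-2\Delta_j},\qquad\Big|\frac{P_j(z)}{U_j(z)}-a_j\cdot(z-\lambda)\Big|\le\kappa+|\Lambda|R^{-2n},
\end{equation}
and so that
\begin{equation}\label{W2}
a_{j,i}=0\text{ for }i\le c,\qquad|a_j|\le2,\qquad|a_{j,n}|\le3\kappa,\qquad|\det(a_{j,i})_{c<i,j<n}|\ge n^{-(n-1-c)} .
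\end{equation}
We let $\cN_c(X)$ be the maximum of $|\Lambda|/\prod_j\Delta_j$ over all $c$-witnesses for $X$.
\end{definition}

Taking $\Lambda=\{\lambda\}$ and $P_j=(z_j-\lambda_j)/(3R)$ shows that $\cN_c(X)\ge1$ if $X$ is non-empty. Since $|\Lambda|\lesssim R^n$, the maximum is attained, and an optimal witness has $\Delta_j\lesssim R^n$. The quantity $\cN_c$ is monotone in $X$, and it is invariant under permutations of $x_{c+1},\dots,x_{n-1}$. When $c=n-1$ there are no polynomials, and $\cN_c(X)$ is the largest size of a $2$-separated subset of $X$.

We define the \emph{ratio} $\cR$ of a configuration by
$$\int_X|F_\TT|^2d\nu_c=\cR\cdot r^{-c/2}\,\cN_c(X)\,\mass(\TT),$$
with $\cR=0$ if the left-hand side vanishes.

\begin{theorem}\label{tech}
Every configuration has $\cR\lesssim R^{O(\delta)}$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{sets}]
Take $c=0$, $r=2R$ and $F(x)=\psi_0(x/R)Ef(x)$, and let $\TT$ be the set of all wave packets. By Plancherel's theorem on horizontal hyperplanes, $\mass(\TT)\lesssim\|f\|_2^2$. So Theorem \ref{tech} gives $\int_X|Ef|^2\lesssim R^{O(\delta)}\cN_0(X)\|f\|_2^2$.

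Take an optimal $0$-witness and a point $\lambda\in\Lambda$. On the real ball $B(\lambda,1)$, the equations $P_j=0$ have the form
$$a_j\cdot(z-\lambda)+g_j(z)=0 .$$
Here $|g_j|\le2\kappa$ by \eqref{W1}, and $|\nabla g_j|\le2\kappa$ by Cauchy's estimate. By \eqref{W2}, the matrix $(a_{j,i})_{i,j<n}$ has an inverse whose norm is bounded in terms of $n$.

For each $z_n$ with $|z_n-\lambda_n|\le1/2$, the contraction principle now gives a unique solution $z'$ with $|z'-\lambda'|\le1/2$. These solutions form a smooth arc. Along it, $DP$ has rank $n-1$ and the tangent is within angle $C_n\kappa$ of $e_n$. So $\Gamma(P)\cap B(\lambda,1)$ has length at least $1$. Finally, $\cN_0(X)\le|\Lambda|/\deg P$.
\end{proof}

\subsection{Gluing and lifting curves}

The next proposition is the precise form of \eqref{heur}.

\begin{prop}\label{glue}
Let $O_i\subset\RR^m$ be as in the cellular case of Theorem \ref{part}. Let $X\subset B_R\subset\RR^n$, and suppose that the sets $X_i=X\cap\pi^{-1}(O_i)$ are non-empty. Then
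$$\sum_i\cN_c(X_i)\lesssim d^{m-1}(\log R)^{2m}\,\cN_c(X).$$
\end{prop}

\begin{proof}
Choose an optimal witness for each $X_i$, with set $\Lambda_i$ and polynomials $P_{i,j}$. Sort the indices $i$ into $\lesssim(\log R)^{m-1}$ classes according to the degrees $(\Delta_j)_{c<j<n}$. It suffices to prove that each class $I$ satisfies
\begin{equation}\label{class}
\sum_{i\in I}\cN_c(X_i)\lesssim(d\log R)^{m-1}\cN_c(X).
\end{equation}
If $|I|=1$, this follows from monotonicity. So assume that $|I|\ge2$.

The set $\Lambda=\bigcup_{i\in I}\Lambda_i$ is $2$-separated. Hence $|I|\le|\Lambda|\lesssim R^n$. For a large constant $C$, put $k_j=\Delta_j\lceil C\log R\rceil$, and let $\Delta_j'$ be the power of two in $[2dk_j,4dk_j)$. Define
$$P_j(z)=\frac1{|I|}\sum_{i\in I}q_i(\pi z)^{k_j}P_{i,j}(z).$$
This polynomial has degree at most $dk_j+\Delta_j\le\Delta_j'$, and it is bounded by $1$ for $|z|\le2R$.

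Let $\lambda\in\Lambda_i$, and let $U_{i,j}$ and $a_j$ be the data of the $i$-th witness at $\lambda$. We keep $a_j$ and put
$$U_j(z)=|I|^{-1}q_i(\pi z)^{k_j}U_{i,j}(z).$$
On the ball $|z-\lambda|<2$, \eqref{dominate} gives
$$|U_j|\ge|I|^{-1}R^{-2dk_j-2\Delta_j}\ge R^{-2\Delta_j'}$$
and
$$\Big|\frac{P_j}{U_j}-\frac{P_{i,j}}{U_{i,j}}\Big|\le|I|\,(2/3)^{k_j}R^{2\Delta_j}\le R^{-2n}.$$
Since $|\Lambda|\ge|\Lambda_i|+1$, condition \eqref{W1} holds. So we have a $c$-witness for $X$ with $\Delta'_j\lesssim\Delta_jd\log R$, and \eqref{class} follows.
\end{proof}

\begin{lemma}\label{lift}
If $X'$ is the set in a configuration of codimension $c+1$, then $\cN_{c+1}(X')\le2d\,\cN_c(X')$.
\end{lemma}

\begin{proof}
Take an optimal $(c+1)$-witness. Let $H=\sup_{|z|\le2R}|Q_{c+1}(z)|$. By \eqref{C1} and \eqref{growth}, $H\le3(3R)^d\le R^{2d}$.

Add the polynomial $P_{c+1}=Q_{c+1}/H$ to the witness, and let $\Delta_{c+1}$ be the power of two in $[d,2d)$. At $\lambda\in\Lambda$, take $U_{c+1}=1/H$ and $a_{c+1}=\nabla Q_{c+1}(\lambda)$. The last inequality in \eqref{C1} gives \eqref{W1}. The other inequalities give \eqref{W2}, because the new matrix is block triangular.
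\end{proof}

\subsection{Two lemmas on tubes}

We state these lemmas here and prove them in Section \ref{secgeom}. In both of them $r>K^{10}$. The first bounds the number of places where a tube can cross the set produced by the algebraic case.

\begin{lemma}\label{trans}
Let $Q$ be a real polynomial on $\RR^n$ of degree at most $d$ that satisfies \eqref{wall}, with $s=100n\rho$, at every point of a set $Y$. Let $T$ be a wave packet at scale $r$. In a grid of cubes of side $r/K$, there are $\lesssim d^{n+1}$ cubes that contain a point $x\in Y$ with
\begin{equation}\label{crossing}
\dist(x,\ell_T)\le10\rho\qquad\text{and}\qquad\sup_{z\in\CC^n,\ |z-x|\le10\rho}|v_T\cdot\nabla Q(z)|>K^2r^{-1/2}.
\end{equation}
\end{lemma}

The second lemma passes to a smaller scale. Its last assertion is a form of the transverse equidistribution estimates of \cite{G3,GHI}. We give a proof that needs only two derivatives of $\varphi$.

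\begin{lemma}\label{rescale}
Let $r'=r/K$ or $r'=r/K^4$. Let $Q_1,\dots,Q_c$, $X$, $F$, $\TT$ be data at scale $r$, as in the three items of Definition \ref{config}, and suppose that $X$ lies in a cube of side $r'$. Assume that \eqref{C1} holds with $r'$ in place of $r$. Assume also that
\begin{equation}\label{H}
|v_T\cdot\nabla Q_j(z)|\le(r')^{-1/2}\quad\text{if }x\in X,\ T\in\TT,\ \dist(x,\ell_T)\le10\rho,\ |z-x|\le K(r')^{1/2}.
\end{equation}
Then there are $F'$ and $\TT'$ that form a configuration at scale $r'$ together with the $Q_j$ and $X$. They satisfy $\mass(\TT')\lesssim\mass(\TT)$ and
\begin{equation}\label{approx}
|F_\TT|^2\lesssim|F'_{\TT'}|^2+R^{-50n}\mass(\TT)\qquad\text{on }X .
\end{equation}
Suppose that $r'=r/K$ and that the given data form a configuration at scale $r$. Then the two assumptions hold automatically, and moreover
\begin{equation}\label{gain}
\mass(\TT')\lesssim d^{O(1)}K^{-c/2}\mass(\TT).
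\end{equation}
\end{lemma}

\subsection{The inductive step}

Call a configuration \emph{terminal} if $\cR=0$, or $r\le K^{10}$, or $\nu_c(X)\le R^{-n}$, or $c=n-1$.

\begin{lemma}\label{base}
A terminal configuration has $\cR\lesssim K^{O(1)}$.
\end{lemma}

\begin{proof}
By Lemma \ref{packets}(4), we always have $\cR\lesssim r^{c/2}\nu_c(X)$. This settles the first three cases.

Suppose that $c=n-1$, and let $x\in X$. The vectors $\nabla'Q_j(x)$ form a uniformly independent basis of $\RR^{n-1}$. So for the packets of $\TT$ with $\dist(x,\ell_T)\le\rho$, \eqref{C2} confines $\nabla\varphi(\theta)$ to a ball of radius $O(dr^{-1/2})$. By \eqref{convex}, there are $\lesssim d^{n-1}$ such $\theta$. Lemma \ref{packets}(4) and (5) now give
$$|F_\TT(x)|^2\lesssim d^{n-1}r^{-c/2}\mass(\TT).$$
A maximal $2$-separated subset of $\pi(X)\subset\RR$ lifts to a $2$-separated subset of $X$. Therefore $\nu_c(X)\le4d^c\cN_c(X)$, and so $\cR\lesssim d^{O(1)}$.
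\end{proof}

\begin{prop}\label{step}
Every configuration that is not terminal has a successor, with set $X'$ and ratio $\cR'$, of one of the following kinds.
\begin{enumerate}
\item[(A)] The codimension and scale are unchanged, $\nu_c(X')\le\nu_c(X)/d$, and $\cR\lesssim(\log R)^{O(1)}(\cR'+1)$.
\item[(B)] The codimension is unchanged, the scale is $r/K$, $X'\subset X$, and $\cR\lesssim d^{O(1)}(\cR'+1)$.
\item[(C)] The codimension is $c+1$, the scale is $r/K^4$, and $\cR\lesssim K^{O(1)}(\cR'+1)$.
\end{enumerate}
In (C) we may first permute the coordinates $x_{c+1},\dots,x_{n-1}$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{tech}]
Pass to successors until a terminal configuration is reached. There are at most $n-1$ steps of kind (C), and $O(1/\delta)$ steps of kind (B). While $c$ is fixed, $\nu_c(X)$ does not increase, and it starts out at most $d^n(2R)^n$. So there are $O(1/\delta^2)$ steps of kind (A). Using Lemma \ref{base} at the end, we get
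$$\cR\lesssim(\log R)^{O(1/\delta^2)}\,d^{O(1/\delta)}\,K^{O(1)}\lesssim R^{O(\delta)}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Proposition \ref{step}]
Let $\mu$ be the pushforward of $|F_\TT|^2\nu_c|_X$ under $\pi$. It is non-zero and has bounded density. Apply Theorem \ref{part} to $\mu$ with $s=100n\rho$. Below, an error is called negligible if it is $\lesssim R^{-10n}\mass(\TT)$. Since $\cN_c(X)\ge1$, such errors are absorbed by the term $+1$ in the conclusions.

\medskip
\emph{The cellular case.} Put $X_i=X\cap\pi^{-1}(O_i)$. Let $\TT_i$ be the set of $T\in\TT$ for which the line $\pi(\ell_T)$ meets the $s$-neighborhood of $O_i$. Each $T$ belongs to $\lesssim d\log d$ of the sets $\TT_i$, and the $X_i$ are disjoint. There are $\gtrsim d^m$ cells. So by Proposition \ref{glue} and Markov's inequality, there is an index $i$ with
$$\mass(\TT_i)\lesssim d^{1-m}(\log d)\,\mass(\TT),\qquad\cN_c(X_i)\lesssim d^{-1}(\log R)^{2m}\cN_c(X),\qquad\nu_c(X_i)\lesssim d^{-m}\nu_c(X).$$
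We take the successor with data $X_i$ and $\TT_i$, keeping $F$ and the $Q_j$. Since $m\ge2$, we have $\nu_c(X_i)\le\nu_c(X)/d$.

By Lemma \ref{packets}(5), the packets outside $\TT_i$ make a negligible contribution on $X_i$. So up to a negligible error,
$$\int_X|F_\TT|^2d\nu_c\lesssim(d\log d)^m\int_{X_i}|F_{\TT_i}|^2d\nu_c=(d\log d)^m\,\cR'\,r^{-c/2}\cN_c(X_i)\,\mass(\TT_i).$$
The powers of $d$ cancel, and we obtain (A).

\medskip
\emph{The algebraic case.} Put $Y=X\cap\pi^{-1}(W)$, and regard $Q$ as a polynomial on $\RR^n$ that depends only on $\pi(x)$. Then \eqref{wall} holds on $Y$, and
$$\int_X|F_\TT|^2d\nu_c\lesssim d^{O(1)}\int_Y|F_\TT|^2d\nu_c .$$
Cut the cube containing $X$ into $K^n$ cubes $B$ of side $r/K$. Let $\TT_{B,\mathrm{trans}}$ be the set of $T\in\TT$ for which \eqref{crossing} holds at some $x\in Y\cap B$. Let $\TT_{B,\mathrm{tang}}$ be the rest of $\TT$. Then
\begin{equation}\label{split}
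\int_Y|F_\TT|^2d\nu_c\le2\sum_B\int_{Y\cap B}|F_{\TT_{B,\mathrm{trans}}}|^2d\nu_c+2\sum_B\int_{Y\cap B}|F_{\TT_{B,\mathrm{tang}}}|^2d\nu_c .
\end{equation}

Suppose that the transverse sum is the larger one. For each $B$ that meets $Y$, the data $Y\cap B$ and $\TT_{B,\mathrm{trans}}$ form a configuration at scale $r$. Lemma \ref{rescale} turns it into a configuration at scale $r/K$. Among these, we take as successor one with the largest ratio $\cR'$.

The factor $K^{-c/2}$ in \eqref{gain} compensates exactly for the change from $r^{-c/2}$ to $(r/K)^{-c/2}$. So up to a negligible error, the transverse sum is
$$\lesssim d^{O(1)}\,\cR'\,r^{-c/2}\cN_c(X)\sum_B\mass(\TT_{B,\mathrm{trans}}).$$
By Lemma \ref{trans}, the last sum is $\lesssim d^{n+1}\mass(\TT)$. This gives (B).

Suppose instead that the tangential sum in \eqref{split} is the larger one. Put $r'=r/K^4$. At the cost of a factor $K^{4n}$, we keep a single cube of side $r'$ inside a single cube $B$. Write $\TT^*=\TT_{B,\mathrm{tang}}$. By Lemma \ref{packets}(5), we may discard the points of $Y$ that are not within $\rho$ of the axis of a packet in $\TT^*$.

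At each remaining point $x$, some $T\in\TT^*$ has $|v_T\cdot\nabla Q(x)|\le K^2r^{-1/2}\le\kappa$. Hence $|\partial_nQ(x)|\le3\kappa$. Since $|\nabla Q(x)|\ge1$, we have $|\partial_iQ(x)|\ge1/n$ for some $c<i<n$. At the cost of a factor $n$, we keep only the points with one value of $i$. After permuting coordinates, $i=c+1$. Call the set of these points $Y^*$.

On $Y^*$ we have $|Q|\lesssim\rho$. Changing variables from $x_{c+1}$ to $t=Q(x)$ gives
$$\int_{Y^*}|F_{\TT^*}|^2d\nu_c\le n\int_{|t|\lesssim\rho}\ \int_{Y^*\cap\{Q=t\}}|F_{\TT^*}|^2d\nu_{c+1}\,dt .$$
So there is a value of $t$ for which $X'=Y^*\cap\{Q=t\}$ satisfies
$$\int_{Y^*}|F_{\TT^*}|^2d\nu_c\lesssim\rho\int_{X'}|F_{\TT^*}|^2d\nu_{c+1}.$$
If the left-hand side is zero, then $\cR\lesssim1$. In that case we obtain (B) by applying Lemma \ref{rescale} to any non-empty set $Y\cap B$, with no packets. So we may assume that $X'$ is non-empty.

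Put $Q_{c+1}=Q-t$. We check the assumptions of Lemma \ref{rescale} for the data $Q_1,\dots,Q_{c+1}$, $X'$, $F$, $\TT^*$. For $j\le c$, they follow from \eqref{C1} and \eqref{C2}. For $j=c+1$, they follow from \eqref{wall}, the choice of $Y^*$ and the definition of $\TT^*$, because $K(r')^{1/2}\le10\rho$ and $(r')^{-1/2}=K^2r^{-1/2}$.

The lemma produces a successor of codimension $c+1$ at scale $r'$. Up to a negligible error,
$$\int_X|F_\TT|^2d\nu_c\lesssim K^{O(1)}\rho\cdot\cR'\,(r')^{-(c+1)/2}\,\cN_{c+1}(X')\,\mass(\TT).$$
Now $\rho\,(r')^{-(c+1)/2}\le K^{O(1)}r^{-c/2}$. By Lemma \ref{lift}, $\cN_{c+1}(X')\le2d\,\cN_c(X)$. This gives (C).
\end{proof}

\section{Estimates for tubes near algebraic varieties}\label{secgeom}

Both proofs in this section reduce a question about a tube to questions about polynomials in one variable. To do this, we expand in a Taylor series around the axis of the tube.

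\subsection{Counting transverse crossings}

\begin{proof}[Proof of Lemma \ref{trans}]
For $y\in\CC^n$, write
$$Q(\ell_T(t)+20\rho y)=\sum_\beta p_\beta(t)y^\beta .$$
There are at most $(d+1)^n$ coefficients $p_\beta$, and each has degree at most $d$.

Suppose that $x\in Y$ satisfies \eqref{crossing}. Choose $t_0$ with $|\ell_T(t_0)-x|\le10\rho$. If $y$ lies in the unit polydisc, then $\ell_T(t_0)+20\rho y$ is within distance $s$ of $x$. By \eqref{wall}, $|Q|\lesssim\rho$ at these points. So Cauchy's estimate gives $|p_\beta(t_0)|\lesssim\rho$ for all $\beta$.

On the other hand, by \eqref{crossing} there is a $y$ with $|y|\le1$ and $|\sum_\beta p_\beta'(t_0)y^\beta|>K^2r^{-1/2}$. So some $\beta$ has
$$|p_\beta'(t_0)|\ge(d+1)^{-n}K^2r^{-1/2}.$$
Expanding $p_\beta'/p_\beta$ as a sum over roots, we see that $p_\beta$ has a complex root whose distance from $t_0$ is at most
$$d\,\frac{|p_\beta(t_0)|}{|p_\beta'(t_0)|}\lesssim d^{n+2}\frac r{K^2}\le\frac rK .$$
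The non-constant $p_\beta$ have $\lesssim d^{n+1}$ roots in total. Since $\rho\le r/K$, each root accounts for $O(1)$ cubes.
\end{proof}

\subsection{Passing to a smaller scale}

\begin{proof}[Proof of Lemma \ref{rescale}, except for \eqref{gain}]
First, if $r'=r/K$ and the data form a configuration at scale $r$, then the two assumptions hold because $r'\le r$ and $d\le K^{1/2}$.

Let $x_0$ be the center of the cube of side $r'$ containing $X$. Put
$$\Psi_0(x)=\psi_0((x-x_0)/r'),\qquad F'=\Psi_0F_\TT .$$
By Lemma \ref{packets}(2), $F'$ has Fourier support in $\Sigma_{r'}$. By Lemma \ref{packets}(3), $\|F'\|_2^2\lesssim r'\mass(\TT)$. Decompose $F'$ into wave packets $T'=(\theta',y')$ at scale $r'$, and write $\rho'=d(r')^{1/2}$. The total mass of these packets is $\lesssim\mass(\TT)$.

For a large constant $C$ and for $x\in X$, define
$$\TT(\theta')=\{T=(\theta,y)\in\TT:|\theta-\theta'|\le C(r')^{-1/2}\},\qquad\TT(\theta',x)=\{T\in\TT(\theta'):\dist(x,\ell_T)\le10\rho\}.$$
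Then $F'_{\theta'}=\chi_{\theta'}(D')(\Psi_0F_{\TT(\theta')})$. Put
$$G_{\theta',x}=\chi_{\theta'}(D')(\Psi_0F_{\TT(\theta',x)}).$$
We claim that if $T'=(\theta',y')$, $x\in X$ and $\dist(x,\ell_{T'})\le2\rho$, then
\begin{equation}\label{local}
\frac1{r'}\int\psi_{T'}|F'_{\theta'}-G_{\theta',x}|^2\lesssim R^{-70n}\mass(\TT).
\end{equation}

To see this, let $H$ be the sum of $F_T$ over $T\in\TT(\theta')\setminus\TT(\theta',x)$. Consider a point $z$ with $\dist(z,\ell_{T'})\le2\rho$ and $|z_n-x_n|\le dr'$. It is within $4\rho$ of a point $x+tv(\theta')$ with $|t|\le2dr'$. For $T\in\TT(\theta')$, we have $|t||v(\theta')-v_T|\lesssim d(r')^{1/2}$, which is much smaller than $\rho$. So $z$ is at distance more than $\rho$ from the axis of every packet in $H$, and Lemma \ref{packets}(5) applies at $z$.

Where $|z_n-x_n|>dr'$, we use instead the rapid decay of $\Psi_0$ and the bound $|H|^2\lesssim\mass(\TT)$. Altogether, the integral of $|\Psi_0H|^2$ over the $2\rho$-neighborhood of $\ell_{T'}$ is $\lesssim R^{-90n}\mass(\TT)$. The kernel of $\chi_{\theta'}(D')$ decays rapidly at the scale $(r')^{1/2}\le\rho/d$. Also, $\psi_{T'}\lesssim d^{-N}$ outside the $\rho$-neighborhood of $\ell_{T'}$. This proves \eqref{local}.

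Let $\TT'$ be the set of $T'=(\theta',y')$ with the following two properties. The axis $\ell_{T'}$ passes within $\rho'$ of $X$, and $\TT(\theta',x)$ is non-empty for every $x\in X$ with $\dist(x,\ell_{T'})\le10\rho'$.

The packets that fail the first property are controlled on $X$ by Lemma \ref{packets}(5). There are $\lesssim R^n$ packets with the first property. If one of them fails the second, then $G_{\theta',x}=0$ for some $x$ as in \eqref{local}, and so its mass is $\lesssim R^{-70n}\mass(\TT)$. By Lemma \ref{packets}(4), these packets contribute only to the error term in \eqref{approx}. Since $|F_\TT|\le|F'|$ on $X$, we obtain \eqref{approx}.

It remains to check \eqref{C2} at scale $r'$. Let $T'\in\TT'$, $x\in X$ and $\dist(x,\ell_{T'})\le10\rho'$. Pick $T\in\TT(\theta',x)$. For $|z-x|\le K(r')^{1/2}$ we have $|\nabla Q_j(z)|\le3$. So by \eqref{H},
$$|v_{T'}\cdot\nabla Q_j(z)|\le(r')^{-1/2}+3|v_{T'}-v_T|\lesssim(r')^{-1/2}.$$
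This is at most $d(r')^{-1/2}$ when $R$ is large.
\end{proof}

\subsection{Transverse equidistribution}

We now prove \eqref{gain}, keeping the notation above. Here $r'=r/K$, and \eqref{C1} and \eqref{C2} hold at scale $r$. We may assume that $c\ge1$. The plan is to divide $\TT'$ into groups whose axes lie near a plane of codimension $c$. We then show that the relevant frequencies are too confined for the mass to concentrate near that plane.

\medskip
\emph{Step 1: forming the groups.} Fix $\theta'$, write $v=v(\theta')$, and let $X_{\theta'}=\{x\in X:\TT(\theta',x)\ne\emptyset\}$. By \eqref{C2},
\begin{equation}\label{vtan}
|v\cdot\nabla Q_j(z)|\lesssim(r')^{-1/2}\qquad\text{if }x\in X_{\theta'},\ |z-x|\le Kr^{1/2}.
\end{equation}
Cut $\{x_n=0\}$ into cubes of diameter $\rho/2$, and sweep each cube in the direction $v$ to form a column. Fix a column. Parametrize one of its lines as $\ell(t)$, so that $\ell(t)$ has last coordinate $t$. For $y\in\CC^{n-1}$, write
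$$Q_j(\ell(t)+(\rho y,0))=\sum_\beta p_{j,\beta}(t)y^\beta .$$
If $x\in X_{\theta'}$ lies in the column, then \eqref{vtan} and Cauchy's estimate show that $x_n$ belongs to the set
$$I=\{t\in\RR:|p_{j,\beta}'(t)|\le C(r')^{-1/2}\text{ for all }j,\beta\}.$$
This set is defined by $\lesssim d^{n-1}$ polynomial inequalities of degree at most $d$. So it is a union of $\lesssim d^n$ intervals.

A \emph{group} $Y$ is the set of points of $X_{\theta'}$ in one column whose last coordinate lies in one of these intervals. Choose a point $x_Y$ in each non-empty group. Each $T'\in\TT'$ with frequency $\theta'$ passes within $\rho'$ of a point of $X_{\theta'}$. We assign $T'$ to the group of one such point, and we let $\TT'(Y)$ be the set of packets assigned to $Y$. They all satisfy $\dist(x_Y,\ell_{T'})\le2\rho$.

\medskip
\emph{Step 2: the axes in a group lie near a plane.} Fix $Y$ and write $x=x_Y$. Let $V\subset\RR^{n-1}$ be the span of $\nabla'Q_1(x),\dots,\nabla'Q_c(x)$, and let $\Pi$ be the orthogonal projection onto $V$. Put $\varsigma=d^n(r')^{1/2}$.

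For $\tilde x\in Y$, let $x^*=\tilde x+(x_n-\tilde x_n)v$. We have $|x_n-\tilde x_n|\le r'$, and the interval between these two numbers lies in $I$. Since $Q_j(\tilde x)=0$, the definition of $I$ gives $|Q_j(x^*)|\lesssim\varsigma$. The vector $x^*-x$ is horizontal and has length at most $\rho$. So \eqref{C1} gives
$$|\nabla Q_j(x)\cdot(x^*-x)|\lesssim\varsigma+\frac{\rho^2}{Kr^{1/2}}\lesssim\varsigma .$$
By the uniform independence of the vectors $\nabla'Q_j(x)$, we get $|\Pi(x^*-x)'|\lesssim\varsigma$.

The axes of the packets in $\TT'(Y)$ are parallel to $v$, and they pass within $\rho'\le\varsigma$ of $Y$. So they cross each hyperplane $\{z_n=t\}$ within $O(\varsigma)$ of a single translate of $V^\perp$. Hence $\Psi=\sum_{T'\in\TT'(Y)}\psi_{T'}$ satisfies
\begin{equation}\label{Psi}
\Psi(z',t)\lesssim\big(1+\varsigma^{-1}|\Pi z'-\zeta_t|\big)^{-n}
\end{equation}
for some point $\zeta_t\in V$.

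\medskip
\emph{Step 3: the frequencies are confined.} Let $G=G_{\theta',x}$. For every $t$, the Fourier support of $G(\cdot,t)$ lies in the set $\Xi$ of points within $O(r^{-1/2})$ of the frequency of some packet in $\TT(\theta',x)$. Here we use that $1/r'\le r^{-1/2}$. By \eqref{C2},
$$|v(\xi)\cdot\nabla Q_j(x)|\lesssim dr^{-1/2}\qquad\text{for }\xi\in\Xi .$$
So $\Pi\nabla\varphi$ varies by $O(dr^{-1/2})$ on $\Xi$. If $\xi,\tilde\xi\in\Xi$ and $\xi-\tilde\xi\in V$, then by \eqref{convex},
$$|\xi-\tilde\xi|^2\lesssim(\nabla\varphi(\xi)-\nabla\varphi(\tilde\xi))\cdot(\xi-\tilde\xi)\lesssim dr^{-1/2}|\xi-\tilde\xi| .$$
Thus each translate of $V$ meets $\Xi$ in a set of $c$-dimensional measure $\lesssim(dr^{-1/2})^c$. Using Plancherel's theorem in $V^\perp$ and Cauchy--Schwarz in $V$, we get
$$\sup_{\zeta\in V}\int_{V^\perp}|G(\zeta+y,t)|^2dy\lesssim(dr^{-1/2})^c\,\|G(\cdot,t)\|_2^2 .$$
We combine this with \eqref{Psi} and integrate in $t$. By Lemma \ref{packets}(3), $\|G\|_2^2\lesssim r'\mass(\TT(\theta',x))$. Therefore
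$$\frac1{r'}\int\Psi|G|^2\lesssim(\varsigma dr^{-1/2})^c\,\mass(\TT(\theta',x))\le d^{O(1)}K^{-c/2}\,\mass(\TT(\theta',x)).$$
Applying \eqref{local} to each packet of $\TT'(Y)$, we conclude that
\begin{equation}\label{group}
\mass(\TT'(Y))\lesssim d^{O(1)}K^{-c/2}\,\mass(\TT(\theta',x_Y))+|\TT'(Y)|\,R^{-70n}\mass(\TT).
\end{equation}

\medskip
\emph{Step 4: summing over the groups.} A packet $T\in\TT$ belongs to $\TT(\theta')$ for $O(1)$ values of $\theta'$. Fix one of them. Over a length $O(r')$, the line $\ell_T$ drifts by $O((r')^{1/2})$ relative to the direction $v(\theta')$. So the points of $X$ within $10\rho$ of $\ell_T$ lie in $O(1)$ columns. It follows that $T$ belongs to $\TT(\theta',x_Y)$ for $\lesssim d^n$ groups $Y$.

We sum \eqref{group} over all $\theta'$ and $Y$, and we use $|\TT'|\lesssim R^n$. This gives \eqref{gain}, and it completes the proof of Lemma \ref{rescale} and of Theorem \ref{main}. \qed

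\begin{thebibliography}{CGKOZZ}

\bibitem[Al]{Al} N. Alon, Perturbed identity matrices have high rank: proof and applications, Combin. Probab. Comput. 18 (2009), 3--15.

\bibitem[BRV]{BRV} J. A. Barcel\'o, A. Ruiz and L. Vega, Weighted estimates for the Helmholtz equation and some applications, J. Funct. Anal. 150 (1997), 356--382.

\bibitem[Ba]{Ba} F. Barthe, On a reverse form of the Brascamp--Lieb inequality, Invent. Math. 134 (1998), 335--361.

\bibitem[BCT]{BCT} J. Bennett, A. Carbery and T. Tao, On the multilinear restriction and Kakeya conjectures, Acta Math. 196 (2006), 261--302.

\bibitem[Ca]{Ca} H. Cairo, A counterexample to the Mizohata--Takeuchi conjecture, arXiv:2502.06137.

\bibitem[CGKOZZ]{CGKOZZ} H. Cairo, I. Gottlieb Fenves, V. Kova\v{c}, I. Oliveira, D. Zakharov and R. Zhang, Power loss for the local Mizohata--Takeuchi estimate on smooth hypersurfaces, arXiv:2611.22465.

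\bibitem[CZ]{CZ} H. Cairo and R. Zhang, Power loss for the Mizohata--Takeuchi conjecture on $C^k$ convex hypersurfaces, arXiv:2512.08064.

\bibitem[CHV]{CHV} A. Carbery, T. S. H\"anninen and S. I. Valdimarsson, Disentanglement, multilinear duality and factorisation for non-positive operators, arXiv:2003.03326.

\bibitem[CIW]{CIW} A. Carbery, M. Iliopoulou and H. Wang, Some sharp inequalities of Mizohata--Takeuchi-type, Rev. Mat. Iberoam. 40 (2024), 1387--1418.

\bibitem[CS]{CS} A. Carbery and F. Soria, Pointwise Fourier inversion and localisation in $\RR^n$, J. Fourier Anal. Appl. 3 (1997), 847--858.

\bibitem[F]{F} J. Forster, A linear lower bound on the unbounded error probabilistic communication complexity, J. Comput. System Sci. 65 (2002), 612--625.

\bibitem[G1]{G1} L. Guth, The endpoint case of the Bennett--Carbery--Tao multilinear Kakeya conjecture, Acta Math. 205 (2010), 263--286.

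\bibitem[G2]{G2} L. Guth, A restriction estimate using polynomial partitioning, J. Amer. Math. Soc. 29 (2016), 371--413.

\bibitem[G3]{G3} L. Guth, Restriction estimates using polynomial partitioning II, Acta Math. 221 (2018), 81--142.

\bibitem[GHI]{GHI} L. Guth, J. Hickman and M. Iliopoulou, Sharp estimates for oscillatory integral operators via polynomial partitioning, Acta Math. 223 (2019), 251--376.

\bibitem[GK]{GK} L. Guth and N. H. Katz, On the Erd\H{o}s distinct distances problem in the plane, Ann. of Math. 181 (2015), 155--190.

\bibitem[HWZ]{HWZ} J. Hao, R. Wang and R. Zhang, Global Mizohata--Takeuchi for indicator weights of bounded complexity in $\RR^2$, arXiv:2610.27659.

\bibitem[Mu]{Mu} S. Mulherkar, Random constructions for sharp estimates of Mizohata--Takeuchi type, arXiv:2506.05624.

\bibitem[Sh]{Sh} B. Shayya, Mizohata--Takeuchi with weights satisfying dimensionality properties, arXiv:2612.08904.

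\bibitem[W]{W} M. N. Walsh, Concentration estimates for algebraic intersections, Amer. J. Math. 145 (2023).

\end{thebibliography}

\end{document}
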